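\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\Th}{\Theta}
\newcommand{\pr}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\lap}{\lessapprox}
\newcommand{\tO}{\widetilde{O}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\title{Anomalous dissipation without forcing for the\\ Navier--Stokes equations in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The zeroth law of turbulence predicts that a viscous fluid can lose a definite amount of energy in a fixed time, however small its viscosity. We prove that this occurs for the unforced Navier--Stokes equations in $\R^3$. There is a single finite energy datum, with compactly supported vorticity, whose solutions dissipate any prescribed fraction less than one of their energy along a sequence of viscosities tending to zero. The solutions are global and smooth for positive times. The datum is a pair of colliding vortex rings with infinitely many nested cores. Each core stretches those inside it and hands them almost all of its energy, so that the cascade reaches the viscous scale in finite time.
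\end{abstract}

\section{Introduction}

We study the limit $\nu\to0$ for the incompressible Navier--Stokes equations with no external force,
\begin{equation}\label{NS}\tag{NS}
\pr_t v+v\cdot\nab v+\nab p=\nu\Delta v,\qquad \operatorname{div}v=0,\qquad v(0)=v_0\quad\text{on }\R^3 .
\end{equation}
Regular solutions obey the energy equality
\begin{equation}\label{eneq}
\tfrac12\|v(t)\|_{L^2}^2+\nu\int_0^t\|\nab v\|_{L^2}^2\,ds=\tfrac12\|v_0\|_{L^2}^2 .
\end{equation}
One speaks of \emph{anomalous dissipation} when the second term does not vanish with $\nu$. Our aim is the following theorem.

\begin{thm}\label{thm:main}
Let $0<\eta<1$ and $T>0$. There are a nonzero divergence free $v_0\in L^2(\R^3)$ and viscosities $\nu_n\to0$ such that, for each $n$, \eqref{NS} has a global solution $v^{\nu_n}$ with datum $v_0$, smooth for $t>0$ and obeying \eqref{eneq}, with
\[
\nu_n\int_0^T\|\nab v^{\nu_n}\|_{L^2}^2\,dt\ \ge\ (1-\eta)\,\tfrac12\|v_0\|_{L^2}^2 .
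\]
The datum is axisymmetric without swirl. Its vorticity is integrable, compactly supported, and smooth away from two circles.
\end{thm}

\subsection{Background and Motivation}

Anomalous dissipation is a basic postulate of the theories of Kolmogorov \cite{K41} and Onsager \cite{Ons}. It is the reason for studying rough Euler flows, and it motivates the work of Isett \cite{Is1} on their time regularity and their energy profiles. Rough Euler flows that fail to conserve energy are known to exist \cite{Is2}. Their construction does not show that a viscous fluid behaves in this way.

For the viscous question to be meaningful the data must be precompact in $L^2$, since oscillating data dissipate even under the heat equation. Bru\`e and De Lellis \cite{BDL} obtained anomalous dissipation on the torus with a viscosity dependent force bounded in $C^\alpha$, and their method has been refined in \cite{BCCDS,Che,CP}. In these works the force drives the cascade. Without a force, Jeong and Yoneda \cite{JY} proved lower bounds on the dissipation that tend to zero with $\nu$. In two dimensions there is no anomaly when the vorticity is integrable \cite{DRP,ELN}, and for axisymmetric flows of one sign with more integrable vorticity the inviscid limit conserves energy \cite{NoS}. We know of no earlier example of anomalous dissipation for \eqref{NS}.

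Our flows are head-on collisions of vortex rings. Childress, Gilbert and Valiant \cite{Chi,CGV} described how such rings expand while shedding vorticity. Rigorous growth estimates based on monotone moments were given in \cite{CJ,GMT,EY}, and the rate $t^{4/3}$ of Childress is attained in \cite{Col}. These results concern regular data, for which the cascade takes infinite time.

Several tools below are borrowed. Controlling a thin vortex through the near maximality of its energy is the method of \cite{BCM,BuCM,GJZ,Mey}; the observation that this works over very long times is due to Meyer \cite{Mey}. We also use Delort's symmetrization of the nonlinearity \cite{Del}, confinement by weighted masses \cite{MP}, the one-way transport of vorticity along a wall \cite{ILN}, and parabolic symmetrization \cite{ATL,GGL}. The virial inequality of Section \ref{sec:virial} is a variant of the moment identities in \cite{CJ,GMT,EY}. Throughout, we follow the principle of \cite{Is1} that a fine scale should be differentiated along the coarser flow that carries it.

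\subsection{Statement of Results}

Theorem \ref{thm:main} has a version in which everything is smooth up to $t=0$.

\begin{cor}\label{cor:smooth}
There are smooth data $v_{0,n}\to v_0$ in $L^2(\R^3)$, with compactly supported vorticity, whose global smooth solutions with viscosity $\nu_n$ dissipate at least $(1-2\eta)\frac12\|v_0\|_{L^2}^2$ by time $T$.
\end{cor}

Three limitations should be stated. The result holds along a sequence of viscosities. The velocity $v_0$ is unbounded near the two circles. Finally, the energy travels away from the axis as it cascades, and it is dissipated at a distance that tends to infinity with $n$. The method therefore says nothing about the torus.

\subsection{Strategy of the Proof}

Consider a ring of circulation $\ga$, radius $R$ and core size $\ep$, at height $Z\ll R$ above the plane of symmetry. Its energy is about $\frac{R\ga^2}{4\pi}\log(Z/\ep)$. It drifts toward the plane and runs outward along it with speed $\ga/(4\pi Z)$. As $Z$ decreases, conservation of energy forces $R$ to grow.

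We give the core concentric layers of rapidly decreasing sizes $\ep_j$, with circulations chosen so that layer $j$ has energy about $2^{-j}R$. When $Z$ has come down to $\ep_m$, layer $m$ has spent its energy in doubling $R$, and the layers inside it now hold almost all of the total. Layer $m$ is then left behind, and the next doubling takes very little time. Infinitely many doublings fit in a finite interval.

There are three things to prove. First, the inner layers must survive an enormous number of turnovers inside outer vorticity over which we have no control. We show that their energy stays close to the maximum allowed by rearrangement, and that an empty annulus persists around them. Second, the fractions of energy lost in the successive collisions must be summable. This needs a stability estimate with a sharp constant. Third, the energy that arrives at the viscous scale must be dissipated. This follows from a virial inequality.

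\subsection{Organization of the paper}

Section \ref{sec:prelim} defines the datum, and Section \ref{sec:rearr} contains the rearrangement estimates. The survival of the cores is proved in Section \ref{sec:cores}, the virial inequality in Section \ref{sec:virial}, and the collision estimate in Section \ref{sec:collision}. Section \ref{sec:proof} assembles the proof.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Our flows are axisymmetric without swirl and symmetric under reflection in $\{z=0\}$. They are determined by $\om=\pr_ru_z-\pr_zu_r$ on $Q=\{r,z>0\}$, where $u=(u_r,u_z)$ is the meridional velocity, and $\om$ will be non-negative. We write $x=(r,z)$, $y=(r',z')$, $\bar y=(r',-z')$, $d=|x-y|$ and $\nab^\perp=(\pr_z,-\pr_r)$. Integrals are over $Q$ with respect to $dr\,dz$, unless $dV=r\,dr\,dz$ is indicated, and $\iint K\mu\mu=\iint K(x,y)\mu(x)\mu(y)$. Set
\[
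G(x,y)=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{d^2}{rr'}\Big),\qquad F(s)=\int_0^\pi\frac{\cos\alpha\,d\alpha}{\sqrt{2-2\cos\alpha+s}},\qquad \GG(x,y)=G(x,y)-G(x,\bar y).
\]
A density $\mu\ge0$ has stream function, velocity and energy
\[
\psi_\mu=\int\GG(\cdot,y)\mu(y)\,dy,\qquad u_\mu=r^{-1}\nab^\perp\psi_\mu,\qquad E(\mu)=\tfrac12\iint\GG\mu\mu=\tfrac12\int r|u_\mu|^2 ,
\]
and $\LL\psi_\mu=-r\mu$, where $\LL=\pr_r^2-r^{-1}\pr_r+\pr_z^2$.

The function $F$ is positive and decreasing, it is $O(s^{-3/2})$ at infinity, and $F(s)=\frac12\log\frac1s+c_0+O(s\log\frac1s)$ at $0$. Both expansions may be differentiated \cite{FS}. Hence, with a differentiable error whose constants are polynomial in $r+1/r$,
\begin{equation}\label{expand}
G=\frac{\sqrt{rr'}}{2\pi}\Big(\log\frac{\sqrt{rr'}}{d}+c_0\Big)+O(d^2|\log d|)\qquad\text{for } d\le \tfrac12\min(1,r),
\end{equation}
and everywhere
\begin{equation}\label{kernel}
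0\le\GG\le C\sqrt{rr'}\log\Big(1+\frac{4zz'}{d^2}\Big),\qquad G\le Cr\Big(1+\log_+\frac rd\Big),\qquad |\nab_xG|\le\frac{Cr}{d}.
\end{equation}
If $\mu\le Kr$ has mass $M\le K$, it follows that
\begin{equation}\label{bdd}
|u_\mu|\le C\sqrt{KM(1+r)},\qquad \psi_\mu\le CrM\log\big(2+Kr^3/M\big),
\end{equation}
and $u_\mu$ is locally log-Lipschitz with constant $C(K(1+r)+M)$. To \emph{symmetrize} a double integral is to average its kernel over the exchange of $x$ and $y$. This removes the leading singularity of $\nab_xG$.

For $\phi$ odd in $z$, integration by parts gives, with $u=u_\mu$,
\begin{equation}\label{stress}
\int\mu\,u\cdot\nab\phi=\int\Big[\phi_{rz}(u_r^2-u_z^2)-\frac{\phi_z}{r}u_r^2+\Big(\phi_{zz}-\phi_{rr}+\frac{\phi_r}r\Big)u_ru_z\Big]-\frac12\int_{r=0}\phi_zu_z^2\,dz .
\end{equation}

The vorticity equation is
\begin{equation}\label{vort}
\pr_t\om+\nab\cdot(u\om)=\nu\LL^*\om,\qquad u=u_\om,\qquad\om|_{\pr Q}=0 .
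\end{equation}
For $\om_0\in L^1$, Gallay and \v{S}ver\'ak \cite{GS} proved that there is a unique global mild solution in $C([0,\infty);L^1)\cap C((0,\infty);L^\infty)$, and that it depends continuously on $\om_0$. It is smooth for $t>0$. If $E(\om_0)<\infty$, approximation by smooth data gives the energy inequality. Equality holds between positive times, and hence from $t=0$ by lower semicontinuity. In our variables \eqref{eneq} reads $\frac d{dt}E(\om)=-\nu\int r\om^2$.

A \emph{piece} is a non-negative solution $\mu$ of the linear equation \eqref{vort} with the same $u$. Its mass and $\|\mu/r\|_\infty$ are non-increasing, and Nash's argument gives $\mu/r\le C(\nu t)^{-3/2}\int\mu(0)$ \cite{FS}. Also
\begin{equation}\label{weak}
\frac d{dt}\int\phi\mu\le\int(\pr_t\phi+u\cdot\nab\phi+\nu\LL\phi)\mu\qquad\text{if }\phi\ge0\text{ on }\pr Q,
\end{equation}
with equality if $\phi=0$ on $\pr Q$.

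\subsection{The initial datum}

Let
\[
L_j=2^{j^2},\qquad\ep_j=e^{-L_j},\qquad P_j=\ep_{j-1}^{-1},\qquad g_j=(2^{-j}/L_j)^{1/2},\qquad\ga_j=\sum_{i\ge j}g_i .
\]
Fix a large integer $j_0$, and put $X_0=(1,P_{j_0}^{-11})$. For $j\ge j_0$ let $\om_{0,j}\ge0$ be smooth, radial about $X_0$ and of mass $g_j$, with
\[
\operatorname{supp}\om_{0,j}\subset\{\ep_j^2\le|x-X_0|\le\ep_j\},\qquad\om_{0,j}\le(1+\ep_j)\frac{g_j}{\pi\ep_j^2}.
\]
The datum is $\om_0=\sum_{j\ge j_0}\om_{0,j}$. By \eqref{expand}, its energy is $E_0=(1+o(1))2^{1-j_0}/4\pi$ as $j_0\to\infty$. For $n>j_0$ the viscosity is
\[
\nu=\nu_n=\ep_n^2/P_n .
\]
For $j_0\le j<n$ let $\om_j$ be the piece with datum $\om_{0,j}$. Let $\om_n$ be the piece with datum $\sum_{j\ge n}\om_{0,j}$. We write $\om_{\ge m}=\sum_{j=m}^n\om_j$, and similarly $\om_{>m}$ and $\om_{<m}$. Put $t_*=\ep_n^{100}$. Then $\om_j\le r\ep_j^{-C}$ for all $j\le n$ and $t\ge t_*$.

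\subsection{Conventions on constants}

The letters $C,c$ denote absolute constants. A large absolute constant $A$ is fixed after all of them. Then $j_0$ is taken large depending on $A,\eta,T$, and finally $n$ is taken large. We only consider times $t\le1$.

When working at a level $m\in[j_0,n]$ we write $\ep,L,P,\ga$ for $\ep_m,L_m,P_m,\ga_m$, and the subscript $+$ refers to level $m+1$. We write
\[
a\lesssim b\ \text{ if }\ a\le2^{Cm}b,\qquad\qquad a\lap b\ \text{ or }\ a=\tO(b)\ \text{ if }\ |a|\le P^Cb .
\]
Note that $2^{Cm}\ll\log P$, that $L^C+\ga_+^{-C}\le P$, and that $P^{CA}\le\ep^{-1/1000}$. Also $\ga^2L\approx2^{-m}$, $\ga^2\log P\approx2^{1-3m}$, and $\om_{<m}\le CP^2r$.

A density is \emph{negligible} at level $m$ if it is a sum, over $m\le j\le n$, of densities of mass at most $e^{-L_j^2/3}$ that are bounded by $r\ep_j^{-C}$. By \eqref{bdd}, its velocity and stream function are smaller than $\ep^{100}$ on the bounded sets that we consider.

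\section{Rearrangement estimates}\label{sec:rearr}

We first define the largest planar energy that $\om_{\ge m}$ can have. At level $n$, let $\xi=\om_n/r$ and
\[
M(t,s)=\sup_{V(\mathcal F)=s}\int_{\mathcal F}\xi\,dV,\qquad s_1=e^{15}\ep^2,\qquad\zeta(s)=\min(1,s/s_1)^L .
\]
Here $V(\mathcal F)=\int_{\mathcal F}dV$. Define
\[
\TT=\int_0^{s_1}\zeta\,(\ga^2-M^2)\frac{ds}s,\qquad 8\pi\Th_n^*(t)=\int_0^{s_1}M^2\frac{ds}s-\ga^2\log\frac{s_1}\pi+\TT .
\]
For $m<n$ put
\begin{equation}\label{recur}
4\pi\Th_m^*=4\pi\Th_{m+1}^*+g_m^2\big(L_m+\tfrac14\big)+2g_m\ga_{m+1}\big(L_m+\tfrac12\big).
\end{equation}
We set $\TT_m=\TT$ if $m=n$, and $\TT_m=0$ otherwise. Let $k_b(d)=\log_+(b/d)$, and at level $m$ let $a=P\ep$.

\begin{lem}\label{lem:static}
If $0\le\mu\le\om_{\ge m}(t)$ and $X=(R,Z)$ with $R\ge\frac14$, then
\[
\frac1{4\pi}\iint k_a\,\mu\mu\le\Th_m^*(t)-\frac{\TT_m}{8\pi}+\frac{\ga^2}{4\pi}\log(a\sqrt R)+C\ep+C\int|x-X|\mu .
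\]
In particular $\Th_m^*\ge\frac{\ga^2}{4\pi}\log\frac1a-C\ep\ge c2^{-m}$.
\end{lem}

\begin{proof}
The map $\Upsilon(x)=(r^2/(2\sqrt R),\sqrt R\,z)$ carries $dV$ to Lebesgue measure, and
\[
|\Upsilon x-\Upsilon y|\le\sqrt R\,d\,(1+C|x-X|+C|y-X|).
\]
So it suffices to show, for $b\ge10^4\ep$, that the image of $\om_{\ge m}$ satisfies
\[
\iint k_b\le4\pi\Th_m^*-\tfrac12\TT_m+\ga^2\log b+C\ep .
\]
Let $m=n$. By Riesz's rearrangement inequality we may take the image to be radial and decreasing. Let $\pi a_1^2=s_1$, so that $b\ge2a_1$. The average of $k_b$ over two concentric circles, the larger of radius $\rho$, equals $\log(b/\rho)$ if $\rho\le a_1$. If $\rho>a_1$, rescaling the circles shows that it is at most $\log(b/a_1)$. Integration gives the claim.

For $m<n$ use downward induction. The image of $\om_m$ has mass at most $g_m$ and density at most $(1+3\ep)g_m/\pi\ep^2$. Its self-interaction and the supremum of its potential are largest for a uniform disc. They are therefore at most $g_m^2(\log b+L+\frac14+C\ep)$ and $g_m(\log b+L+\frac12+C\ep)$.
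\end{proof}

Viscosity lowers the energy of the innermost core. The next lemma shows that it lowers $\Th_n^*$ at the same rate, with an error given by a first moment.

\begin{lem}\label{lem:visc}
The functions $\Th_m^*$ are non-increasing. Let $X=(R,Z)$ with $\frac14\le R\le2^{4n}$, and let $d_X=\min(|x-X|,R)$. Then, at level $n$,
\[
\dot\Th_n^*\le-\nu R\|\xi\|_{L^2(dV)}^2+P^{-1/2}\TT+\ep^{10}+C\nu\int_0^\infty\frac{M(s_\lambda)}{s_\lambda}\int_{\{\xi>\lambda\}}d_X\,dV\,d\lambda ,
\]
where $s_\lambda=V(\{\xi>\lambda\})$.
\end{lem}

\begin{proof}
We follow \cite{ATL}. The function $\xi$ solves $\pr_t\xi+u\cdot\nab\xi=\nu(\pr_r^2+\frac3r\pr_r+\pr_z^2)\xi$. It is analytic in $x$ for $t>0$, so its level sets are null. For a regular value $\lambda$, the drift $u$ contributes nothing and the axis contributes a non-positive term, so
\[
(\pr_tM)(s_\lambda)=\int_{\{\xi>\lambda\}}\pr_t\xi\,dV\le-\nu\int_{\{\xi=\lambda\}}r|\nab\xi| .
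\]
Thus $M$, and with it $\Th_m^*$, is non-increasing. Let $p_\lambda=\int_{\{\xi=\lambda\}}r$. The coarea formula and Cauchy--Schwarz give
\[
\dot\Th_n^*=\frac1{4\pi}\int(1-\zeta)\frac Ms\pr_tM\,ds\le-\frac\nu{4\pi}\int_0^\infty(1-\zeta(s_\lambda))\frac{M(s_\lambda)}{s_\lambda}\,p_\lambda^2\,d\lambda .
\]
Let $\beta=(R-2|x-X|)_+\le r$ and $\mathcal F=\{\xi>\lambda,\ \beta>0\}$. The planar Sobolev inequality for $\beta1_{\mathcal F}$ gives $p_\lambda\ge2\sqrt\pi\|\beta1_{\mathcal F}\|_2-2|\mathcal F|$. We have $\beta^2\ge r(R-10d_X)$ everywhere, and $|\mathcal F|^{3/2}\le C\int_{\mathcal F}|x-X|$. Hence
\[
p_\lambda^2\ge4\pi Rs_\lambda-C\int_{\{\xi>\lambda\}}d_X\,dV .
\]
Now $\int M(s_\lambda)\,d\lambda=\|\xi\|^2_{L^2(dV)}$. For the term containing $\zeta$, an integration by parts gives
\[
\int\zeta(s_\lambda)M(s_\lambda)\,d\lambda\le\ga\int_0^{s_1}\zeta'\,\pr_sM\,ds\le\ga\int_0^{s_1}\zeta''(\ga-M)\,ds\le L^2\ep^{-2}\TT+\ep^{11}.
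\]
In the last step we used $\zeta\le\ep^{15}$ for $s\le\ep^2$. Finally, $\nu RL^2\ep^{-2}\le P^{-1/2}$.
\end{proof}

The layers $j>n$ are smoothed before the time $t_*$. We check that this leaves the energy almost maximal.

\begin{lem}\label{lem:initial}
Let $d_j$ be the distance to the initial support of $\om_j$. For $0<t\le t_*$,
\begin{equation}\label{gauss}
\int\exp\big(c\,t^{-1/5}\min(d_j,\sqrt{d_j})\big)\,\om_j(t)\le C .
\end{equation}
Moreover $E(\om(t_*))\ge E_0-C2^{-n}$. For each $m$, the restriction $\mu$ of $\om_{\ge m}(t_*)$ to $B(X_0,2\ep)$ satisfies
\begin{equation}\label{start}
\Th_m^*(t_*)\le\frac1{4\pi}\iint\log\frac1d\,\mu\mu+\tO(\ep).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{bdd}, $|u(s)|\le C(\nu s)^{-3/4}\sqrt{1+r}$. Apply \eqref{weak} on $[0,t]$ to the weight in \eqref{gauss}, smoothed at scale $t^{1/5}$ and made independent of $r$ near the axis. The resulting Gronwall exponent is $C\nu^{-3/4}t^{1/20}\le1$. This proves \eqref{gauss}.

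Let $m=n$. At $t=0$, each layer differs from a uniform disc by a relative amount $O(\ep_j)$. Newton's theorem then gives \eqref{start} at $t=0$, and $\Th_n^*(0)\le C2^{-n}$. Let $q_0=\nu\int_0^{t_*}\|\xi\|_{L^2(dV)}^2$. Use Lemma \ref{lem:visc} with $X=X_0$. The region $d_X\le2\ep$ contributes at most $C\ep\nu\|\xi\|^2_{L^2(dV)}$ to the error, and the rest is controlled by \eqref{gauss}. So
\[
\Th_n^*(t_*)\le\Th_n^*(0)-(1-C\ep)q_0+\ep .
\]
In particular $q_0\le C2^{-n}$, which gives the bound on $E(\om(t_*))$. Next,
\[
\frac d{dt}E(\om_n)=\int\om_n\,u_{\om_{<n}}\cdot\nab\psi_{\om_n}-\nu\int r\om_n^2 .
\]
The first term is $\lap(\nu t)^{-3/4}$. With Fatou's lemma at $t=0$, we get
\[
E(\om_n(t_*))\ge E(\om_n(0))-(1+C\ep)q_0-\ep .
\]
At both times, \eqref{expand} shows that $E(\om_n)$ equals $\frac1{4\pi}\iint\log\frac1d\,\mu\mu$ plus the same constant, up to $\tO(\ep)$. This proves \eqref{start} for $m=n$.

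For $m<n$, \eqref{gauss} and the density bound show that $\om_m(t_*)$ differs from the uniform disc by $O(\ep)$ in $L^1$. Also $\om_{>m}$ lies within $2\ep_+$ of $X_0$, up to a negligible density. So \eqref{start} follows from \eqref{recur} by downward induction.
\end{proof}

\section{The motion of the cores}\label{sec:cores}

\subsection{The Main Lemma}

Fix a smooth non-increasing $\chi$ with $\chi=1$ on $[0,3]$ and $\chi=0$ on $[4,\infty)$. At level $m$, given a point $X=(R,Z)$, put $\varrho=|x-X|$ and
\begin{gather*}
\de=R^{-1/2}\ep^{1/2}P^A,\qquad\de_1=P^A\de,\qquad Z_*=\ep^{1/2}P^{3A},\\
\mu=\chi(\varrho/\de)\,\om,\qquad w=(1-\chi(8\varrho/\de_1))\,\om_{<m},\qquad I_k=\int\varrho^k\mu .
\end{gather*}
The \emph{center} $X=X_m(t)$ is determined by
\begin{equation}\label{center}
\int(r^2-R^2)\mu=0,\qquad\int\sqrt r\,(z-Z)\mu=0 .
\end{equation}
These conditions imply $|\int(x-X)\mu|\le CI_2$. The Hamiltonian of a thin ring and its self-induced velocity are
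\[
H(X,\theta)=R\theta+\frac{\ga^2R}{4\pi}\Big(\frac32\log R+c_0\Big)-\frac{\ga^2}2G(X,\bar X),\qquad U=\frac1{\ga R}\nab^\perp_XH .
\]
For small $Z$ we have, with an error that may be differentiated,
\begin{equation}\label{Hsmall}
H=R\Big[\theta+\frac{\ga^2}{4\pi}\log(2Z\sqrt R)\Big]+O(2^{Cm}Z^2|\log Z|).
\end{equation}
We define the internal energy $\theta=\theta_m(t)$ by
\begin{equation}\label{theta}
E(\mu)+\int\psi_w\mu=H(X,\theta)+\ga\psi_w(X).
\end{equation}

\begin{lem}[Main Lemma I]\label{lem:main1}
There are times $t_*<T_{j_0}\le\dots\le T_n\le1$ and $C^1$ centers $X_m$ on $[t_*,T_m]$, with $X_m(t_*)=X_0+O(\ep)$, $Z\ge Z_*$ and $\frac14\le R\le2^{3m}$. At $t=T_m$, either $T_m=1$, or $Z=Z_*$, or $R\le\frac13$. On $[t_*,T_m]$ the following hold.
\begin{enumerate}
\item[(a)] $\displaystyle\int_{2\de\le\varrho\le\de_1}\om+\int_{\varrho\ge2\de}\om_{\ge m}+\int_{\varrho\le\de_1}\om_{<m}\le e^{-L^2/2}$.
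\item[(b)] $I_1\lap\ep$, \ $|\theta-\Th_m^*|\lap\ep/Z$, \ and $|E(\mu)-H(X,\theta)|\lap\ep$.
\item[(c)] $\dot X=U+u_w(X)+(\tO(\ep/Z^2),\tO(\ep/Z))$, \ and $R\dot\theta=-\nu\int r\mu^2+\tO(\ep/Z^2)$.
\item[(d)] $|\dot Z|\lap1$, and $\dot Z\le-\ga/(2R)$ whenever $Z\le P^{-10}$.
\item[(e)] $\int\exp(2|x|^{1/2})\,\om\le\exp(P^C)$.
\end{enumerate}
Furthermore, for all $t\ge t_*$,
\begin{equation}\label{nash}
\om_n\le\frac{Cr}{\nu\min(t,T_n)}+(\text{a density that is negligible at level }n).
\end{equation}
\end{lem}

We use downward induction on $m$, with $T_{n+1}=1$. By \eqref{gauss}, (a) holds at $t_*$ with room to spare. While (a) holds, the implicit function theorem continues $X$. We assume (a) and $R\le2^{4m}$ on a time interval, and improve both. We stop when $Z=Z_*$, or $R=\frac14$, or $t=T_{m+1}$. Since $|X_+-X|\le3\de$, the last case gives $t=1$ or $R\le\frac14+3\sum_{j\ge m}\max\de_j\le\frac13$, where $\de_j$ is the radius $\de$ of level $j$ in this sum only.

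\subsection{Consequences of confinement}

By (a) at the levels $j\ge m$, the discs $B_j=\{\varrho\le3\de\}$ of these levels are nested. Outside $B_{m+1}$, the density $\om_{>m}$ is negligible at level $m+1$. Let $\mu_+$ be its restriction to $B_{m+1}$, with $\mu_+=0$ if $m=n$.

It follows that $\om-\mu-w$ is negligible and supported in $\varrho\ge3\de$. In the region $\frac52\de\le\varrho\le\de_1$, which contains the gradients of both cutoffs, all the vorticity is negligible and $|u|\le\ep^{-C}$. We may therefore treat $\mu$ and $w$ as pieces, with $u=u_\mu+u_w$ and $\int\mu=\ga$, at the cost of errors $O(\ep^{50})$. On the support of $\mu_+$, the omitted velocity is smooth with derivatives $O(\ep^{50})$, and its work is estimated by symmetrizing. We omit these errors.

The flux of any piece through these cutoffs is at most $\ep^{-C}\int_{2\de\le\varrho\le\de_1}\om$. So to improve (a) it is enough to prove
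\begin{equation}\label{goal}
\int_{2\de\le\varrho\le\de_1}\om\le Ce^{-L^2}.
\end{equation}

To prove \eqref{nash}, take $m=n$, and let $\om^\flat\le\om_n$ be the solution with the same datum that is absorbed on the line $r=\frac18$. On $\{r>\frac18\}$ the planar Nash inequality is available, and Nash's argument gives $\om^\flat\le Cr/(\nu t)$. By \eqref{gauss} and the flux bound, $\om_n-\om^\flat$ is negligible. After $T_n$ we evolve both parts as pieces.

The density $\mu-\mu_+$ has logarithmic potential $\lesssim L$. The bound $E(\mu_+)\le E_0$ gives $\iint|\log d|\,\mu_+\mu_+\lesssim1$. On the support of $\mu_+$ we have $\varrho\le2I_1/\ga_++6\de_+$. Splitting the integral accordingly, and using $|x-X|\le|y-X|+d$ for mixed pairs, we find
\begin{equation}\label{logmom}
\iint|x-X|\,(1+|\log d|)\,\mu\mu\lap I,\qquad I:=I_1+\ep .
\end{equation}

Since $\mu$ has diameter at most $8\de\ll Z$, \eqref{expand} gives $E_0\ge E(\mu)\ge cR\ga^2\log P$. This improves the bound on $R$ to $R\le2^{3m}$.

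Away from $B(X,1)$ we have $|u|\lap\sqrt{1+r}$. We show below that $Z\lap1$. Then (e) follows from \eqref{weak} and \eqref{gauss}, on taking the weight to be constant on a ball of radius $P^C$.

\subsection{Equations for the center and the internal energy}

In this subsection, $Z$ in a denominator means $\min(Z,1)$. This is immaterial once we know that $Z\lap1$. Let
\[
\Th=\frac1{4\pi}\iint\log\frac1{\sqrt R\,d}\,\mu\mu .
\]
By \eqref{expand} and \eqref{logmom}, $E(\mu)=H(X,\Th)+\tO(I/Z)$. On the support of $\mu$ we have $|\nab\psi_w|+|\nab^2\psi_w|\lap1$. Hence
\begin{equation}\label{thTh}
|\theta-\Th|\lap I/Z,\qquad|E(\mu)-H(X,\theta)|\lap I .
\end{equation}

We differentiate \eqref{center} using \eqref{weak}, and begin with the kernel $G(x,y)$. For $\phi=r^2$ it contributes $2\iint\pr_zG\,\mu\mu=0$. For $\phi=\sqrt r(z-Z)$ it contributes
\[
\iint\Big(\tfrac12r^{-3/2}(z-Z)\pr_zG-r^{-1/2}\pr_rG\Big)\mu\mu .
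\]
Insert \eqref{expand}. The terms in which the derivative falls on $\log d$ symmetrize to
\[
\frac{\sqrt{rr'}}{4\pi d^2}\Big[(r^{-1/2}-r'^{-1/2})(r-r')-\frac12\Big(\frac{z-Z}{r^{3/2}}-\frac{z'-Z}{r'^{3/2}}\Big)(z-z')\Big]=-\frac1{8\pi\sqrt R}+\tO(|x-X|+|y-X|).
\]
The other terms are $-\frac12r^{-3/2}G-\frac1{4\pi}r^{-3/2}\sqrt{rr'}+\tO(d|\log d|)$. The total is
\[
-R^{-1/2}\Big[\Th+\frac{\ga^2}{4\pi}\Big(\frac32\log R+c_0+\frac32\Big)\Big]+\tO(I).
\]

The reflected kernel contributes $-2\pr_zG(x,\bar y)$ for the first test function. This has Lipschitz constant $\lap Z^{-2}$. For the second it symmetrizes to
\[
\tfrac12R^{-1/2}(\pr_r+\pr_{r'})G(x,\bar y)+\tO\big((|x-X|+|y-X|)/Z\big).
\]
The main term has Lipschitz constant $\lap1/Z$, because $\pr_r+\pr_{r'}$ annihilates $|x-\bar y|$. The field $u_w$ may be frozen at $X$ with error $\tO(I)$, and the viscous terms are $O(\nu)$. Comparing with the derivatives of $H$, we obtain
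\begin{equation}\label{ode}
\dot X=U+u_w(X)+\big(\tO(I/Z^2),\tO(I/Z)\big).
\end{equation}

In particular $|\dot R|\lap1/Z$ and $|\dot Z|\lap1$, so $Z\lap1$. Suppose that $Z\le P^{-10}$. The component $u_{w,z}$ is odd in $z$ and log-Lipschitz, so $|u_{w,z}(X)|\le P^3Z$. We have $I/Z\lap P^{-2A}$ and $4\pi\Th\ge-\ga^2\log(8\de\sqrt R)$. So $\pr_RH\ge\ga^2$ by \eqref{Hsmall}, and (d) follows. As a consequence,
\begin{equation}\label{timeint}
\int_{t_*}^t\frac{ds}{Z}\lap1,\qquad\int_{t_*}^t\frac{ds}{Z^2}\lap\frac1{Z(t)},\qquad\max_{s\le t}\frac1{Z(s)}\lap\frac1{Z(t)} .
\end{equation}

The time derivative of the left side of \eqref{theta} is $\int\mu\,\pr_t\psi_w-\nu\int r\mu^2$, since $u\cdot\nab(\psi_\mu+\psi_w)=0$. On the right side, $\nab(H+\ga\psi_w)$ is orthogonal to $U+u_w(X)$, and only the errors in \eqref{ode} remain. We have
\[
\pr_t\psi_w(x)=\int w\,u\cdot\nab_y\GG\,dy,\qquad |u(y)|\lap|y-X|^{-1}+\sqrt{1+r'}\quad\text{on }\operatorname{supp}w .
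\]
Hence $|\nab^k\pr_t\psi_w|\lap\de_1^{-k}$ on the support of $\mu$, for $k=1,2$. A Taylor expansion at $X$ now gives
\begin{equation}\label{thetadot}
R\dot\theta=-\nu\int r\mu^2+\tO\big(I/Z^2+I_2/\de_1^2\big).
\end{equation}

\subsection{The energy stays almost maximal}

Let $S=\iint\log_+(d/a)\,\mu\mu$ and $D=\Th_m^*-\theta$. We have $d^k\le(ea)^k+(8\de)^k\log_+(d/a)$ on the support of $\mu$. So \eqref{center} and Jensen's inequality give
\begin{equation}\label{moments}
I\lap\ep+\de S,\qquad I_2\lap\ep^2+\de^2S .
\end{equation}
Since $4\pi\Th=\iint k_a\,\mu\mu-\ga^2\log(a\sqrt R)-S$, Lemma \ref{lem:static} and \eqref{thTh} give $S+\frac12\TT_m\le4\pi D+\tO(I/Z)$. As $\de/Z\lap P^{-2A}$, we conclude that
\begin{equation}\label{coerce}
S+\TT_m\le CD+\tO(\ep/Z).
\end{equation}

Put $\dot q=\nu R_n\|\xi\|^2_{L^2(dV)}$ and $q(t_*)=0$, where $R_n$ is the radius of $X_n$. First let $m=n$. By \eqref{nash}, the last term in Lemma \ref{lem:visc} is $\lap I/t$, and $\nu R^{-1}\int r\mu^2\le\dot q+\tO(I/t)$. So \eqref{thetadot} gives
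\[
\dot D\le P^{-1/2}\TT+\tO\big(I(Z^{-2}+t^{-1})+I_2/\de_1^2\big).
\]
Insert \eqref{moments} and \eqref{coerce}. By \eqref{timeint}, the coefficient of $D_+$ has time integral at most $CP^{-1/2}+P^{C-2A}$. The other terms have integral $\lap\ep/Z$. Also $D(t_*)\lap\ep$ by \eqref{start}. Gronwall's inequality yields
\begin{equation}\label{Dbound}
|D|+S+\TT_m\lap\ep/Z,\qquad I\lap\ep,\qquad I_2\lap\ep^2+\de^2\ep/Z .
\end{equation}
Returning to Lemma \ref{lem:visc}, we also get
\begin{equation}\label{qbound}
\Th_n^*(t)+q(t)\le\Th_n^*(t_*)+\ep_n^{1/3},\qquad\text{and so}\qquad q\le C2^{-n}.
\end{equation}

Now let $m<n$. The outer layers are bounded by $Cr\ep_{n-1}^{-2}$, and $|X_n-X|\lap I$. Therefore
\begin{equation}\label{disq}
\nu R^{-1}\int r\mu^2\le(1+\tO(I))\,\dot q+\ep_n .
\end{equation}
By \eqref{recur}, \eqref{thetadot} and \eqref{qbound},
\[
D(t)\lap\ep+\int_{t_*}^t\big(I(Z^{-2}+\dot q)+I_2/\de_1^2\big)\,ds .
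\]
The same Gronwall argument gives \eqref{Dbound}. This proves (b) and (c).

\subsection{The annulus stays empty}

It remains to prove \eqref{goal}. Let $\rho$ be $\de$ or $\de_1$, and consider the annulus $\rho\le\varrho\le2\rho$. If $\rho=\de$, let $\mu_s$ be the part of $\mu$ in $\varrho\ge\de/4$. If $\rho=\de_1$, let $\mu_s=0$. The mass of $\mu_s$ is at most $16I_2/\de^2$, and $\mu_s$ does not meet $\mu_+$. Put $u^\circ=u-u_{\mu_s}$. We construct a function $\Psi$ on the annulus with
\begin{equation}\label{Psi}
\big|\nab^k\big(\Psi+\log(\sqrt R\varrho)\big)\big|\le P^{-1}\rho^{-k}\quad(k\le2),\qquad\int\sup_x|(\pr_t+u^\circ\cdot\nab)\Psi|\,dt\le P^{-1}.
\end{equation}

\paragraph{The moving frame.} For a vector $b$ let $h_b(x)=b_r\sqrt{Rr}\,(z-Z)-\frac12b_z(r^2-R^2)$. Then
\[
r^{-1}\nab^\perp h_b=b-\frac{b_r}{2R}(x-X)+O(|b|\varrho^2).
\]
The field $\mathcal V=\dot X-\frac{\dot R}{2R}(x-X)$ transports the coordinate $\sqrt R(x-X)$. Define
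\[
\Psi_0=\frac{2\pi}{\ga R}\big[\ga\GG(x,X)-h_U(x)\big]-\frac32\log R-c_0+\frac{2\pi}RG(X,\bar X).
\]
By \eqref{expand}, the $k$th derivatives of $\Psi_0+\log(\sqrt R\varrho)$ are $\lap\rho^{1-k}/Z$. Regard this sum as a function of $\sqrt R(x-X)$, $R$, $Z$ and $\theta$. Its derivatives in the last three variables are $\lap\rho/Z$, $\rho/Z^2$ and $\rho$. For the first of these we use again that $\pr_r+\pr_{r'}$ annihilates $|x-\bar y|$. So
\[
|(\pr_t+\mathcal V\cdot\nab)\Psi_0|\lap\rho/Z^2+\rho|\dot\theta| .
\]
Next put
\[
\widetilde\GG(x,y)=\GG(x,y)-\GG(X,y)-h_{b(y)}(x),\qquad b(y)=R^{-1}\nab_x^\perp\GG(X,y),\qquad\widetilde\psi=\int\widetilde\GG\,w\,dy .
\]
Then $|\nab\widetilde\psi|\lap\rho$. Expanding the field of $\mu-\mu_s$ about $X$, and using (c), we get
\[
u^\circ-\mathcal V=\frac{\ga R}{2\pi r}\nab^\perp\Psi_0+\frac1r\nab^\perp\widetilde\psi+\tO\Big(\frac{I_2}{\rho^3}+\frac\ep{Z^2}+\frac{\rho^2}Z\Big).
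\]
Let $\vartheta$ and $\vartheta'$ be the polar angles of $x$ and $y$ about $X$, and let $\varrho'=|y-X|$. Then
\begin{equation}\label{Psi0}
(\pr_t+u^\circ\cdot\nab)\Psi_0=-\frac{\pr_\vartheta\widetilde\psi}{R\varrho^2}+\tO(\kappa),\qquad\kappa=\frac{I_2}{\de^4}+\frac\ep{\de Z^2}+\frac{\de_1}{Z^2}+\de_1|\dot\theta| .
\end{equation}
We have $\int|\dot\theta|\lap1$ by (c) and the energy equality. So \eqref{timeint} and \eqref{Dbound} give $\int\kappa\,dt\lap P^{-A}$.

\paragraph{Averaging the outer vorticity.} The first term in \eqref{Psi0} is not small, but it oscillates. The core turns the fluid at distance $\varrho$ with angular velocity $\Omega(\varrho)=\ga/(2\pi\varrho^2)$. Set
\[
\Psi=\Psi_0+\frac{2\pi}{\ga R}\int K\,w\,dy,\qquad K=\widetilde\GG\,\frac{\varrho'^2}{\varrho'^2-\varrho^2}\,\zeta_1,\qquad\zeta_1=1-\chi\big(P^4|\varrho'-\varrho|/\rho\big).
\]
On the support of $w$ we have $\varrho'\ge\frac38\rho$. For $\varrho'\le1$, Taylor's formula gives $|\nab_x^i\nab_y^jK|\lap\rho^{2-i}\varrho'^{-2-j}$. Translating $x$, $y$ and $X$ together costs no more than a derivative in $y$. For $\varrho'\ge1$ these quantities are $\lap\rho^{2-i}(1+|y|)^{-1}$. So the $i$th derivatives of $\Psi-\Psi_0$ are $\lap\rho^{2-i}$, and the first part of \eqref{Psi} holds.

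On the annulus, $u^\circ$ is the rotation $\Omega\pr_\vartheta$ up to $\tO(1/Z)$. On the support of $w$, $u$ is $\Omega\pr_{\vartheta'}$ up to $\tO(\sqrt{1+r'}/Z)$. Also $|\dot X|\lap1/Z$. Hence \eqref{weak} gives
\[
(\pr_t+u^\circ\cdot\nab)(\Psi-\Psi_0)=\frac{2\pi}{\ga R}\int w\,\big(\Omega(\varrho)\pr_\vartheta+\Omega(\varrho')\pr_{\vartheta'}\big)K\,dy+\tO(\rho/Z).
\]
The kernel on the right is
\[
\zeta_1\Omega(\varrho)\,\pr_\vartheta\widetilde\GG+\zeta_1\frac{\varrho'^2\,\Omega(\varrho')}{\varrho'^2-\varrho^2}(\pr_\vartheta+\pr_{\vartheta'})\widetilde\GG .
\]
The part of $\widetilde\GG$ coming from $-\frac R{2\pi}\log d$ and its Taylor polynomial is invariant under rotations about $X$. For the remainder, $|(\pr_\vartheta+\pr_{\vartheta'})\widetilde\GG|\lap\rho^2/(\varrho'Z)$ when $\varrho'\le1$ and $\zeta_1\ne0$. So the second term contributes $\tO(\rho/Z)$. The first cancels the main term of \eqref{Psi0}, except on the resonant set $|\varrho'-\varrho|\le4\rho P^{-4}$. That set contributes
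\[
\lesssim\rho^{-1}P^2\int_{|\varrho'-\varrho|\le4\rho P^{-4}}\frac{dy}d\lesssim P^{-2}\log P .
\]
This proves \eqref{Psi}.

\paragraph{The weighted mass.} Let $W=e^{L^2h}$. Here $h=1$ for $2\de\le\varrho\le\de_1$, and $h=0$ for $\varrho\le\de$ or $\varrho\ge2\de_1$. On each of the two annuli, $h$ is a fixed smooth monotone function of the corresponding $\Psi$. This is possible because $\sqrt R\rho$ is constant. We have $|\nab^kW|\le CL^{2k}\rho^{-k}W$.

Apply \eqref{weak} to $W$. By \eqref{Psi}, the terms from $\pr_t+u^\circ\cdot\nab$ and from the viscosity are bounded by $\int W\om$ times a rate whose integral is $o(1)$. The only other term is $\int\mu_s\,u_{\mu_s}\cdot\nab W$. We symmetrize it, using
\[
|\nab W(x)-\nab W(y)|\le CL^4\de^{-2}d\,(W(x)+W(y)).
\]
The other parts of the kernel are $\lesssim|\log d|+1/Z$, and are handled by \eqref{bdd}. The result is $\lap(I_2/\de^4+\ep)\int W\om$. By Gronwall's inequality and \eqref{gauss}, $\int W\om\le C$. This is \eqref{goal}, and Lemma \ref{lem:main1} is proved. \qed

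\medskip

We record two consequences. By (d), $T_m\ge P^{-C}$ if $Z_m(T_m)=Z_*$. By \eqref{nash}, for any $t\ge t_*$ with $t\le T_{m+1}$,
\begin{equation}\label{rate}
\nu\int_{r\le2^{5m}}r\,\om^2\lesssim\frac1{\min(t,T_n)} .
\end{equation}

\section{A virial inequality}\label{sec:virial}

Fix $m$ with $Z_m(T_m)=Z_*$, and let $\bar R=2^{4m}$. Choose a smooth, even, positive function $f(r)$ with
\[
f=\sqrt r\ \text{ on }[\tfrac18,2\bar R],\qquad f=\text{const}\cdot r^{9/10}\ \text{ for }r\ge4\bar R,\qquad c\min(r^2,1)\le rf'/f\le\tfrac9{10}.
\]
Outer vorticity can be dragged far from the axis, where it is strongly stretched. We count that part together with the core. With $C_1$ one more than the constant in Lemma \ref{lem:main1}(e), put
\[
\chi_1=\big[1+\exp\big((1+r^2)^{1/4}-P^{C_1}\big)\big]^{-1},\qquad w'=\chi_1\om_{<m},\qquad\mu'=\om-w',\qquad J=\int fz\,\mu' .
\]
We write $u'=u_{\mu'}$ and $\psi'=\psi_{\mu'}$. By parts (a), (b) and (e) of Lemma \ref{lem:main1},
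\begin{equation}\label{J0}
J(T_m)=\ga\sqrt R\,Z_*\,(1+\tO(\ep)).
\end{equation}

\begin{lem}\label{lem:virial}
Let $t\ge T_m$. If $m<n$, assume that $t\le T_{m+1}$ and $Z_+\ge\ep^{10}$. Then
\begin{equation}\label{vir1}
\dot J\le-2^{-Cm}\int(1+r)^{-11/10}\,r|u'|^2+P^CJ+\ep^5 .
\end{equation}
If $\mu_1\le\om_{\ge m}$ is supported in $\frac15\le r\le R_1$, where $R_1\le\bar R$, then
\begin{equation}\label{vir2}
\dot J\le-R_1^{-3/2}E(\mu_1)+P^CJ+\ep^5 .
\end{equation}
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{hardy}
\int z|u'|^2+\int zr^{-4}\psi'^2\lap J .
\end{equation}
Integration by parts gives $\int zr^{-1}\psi'\mu'=\int z|u'|^2-\frac32\int zr^{-4}\psi'^2$. Hardy's inequality gives $\int z|u'|^2\ge\frac94\int zr^{-4}\psi'^2$. So it suffices to bound $\int zr^{-1}\psi'\mu'$. By \eqref{bdd}, the stream function of $\mu'-\mu_+$ is $\lap rf$. The same holds for $\psi_{\mu_+}$ outside $B(X_+,Z_+)$. Inside this ball $z/r\lesssim Z_+\lap J$, and $\int\psi_{\mu_+}\mu'\le2E_0$. This proves \eqref{hardy}.

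Let $\phi=fz$. By \eqref{weak},
\[
\dot J\le\int\mu'u'\cdot\nab\phi+\int\mu'u_{w'}\cdot\nab\phi+\int\phi\,\om_{<m}|\chi_1'|\,|u|+C\nu J .
\]
We have $\chi_1\lap(1+r)^{-20}$. Hence $|u_{w'}|\lap1$ and $f|u_{w',z}|\lap z\log(2+1/z)$, and the second term is at most $P^CJ+\ep^5$. In the third term use $|\chi_1'|\le\chi_1(1-\chi_1)$. The contribution of $u_{w'}$ is then $\lap J$. By Cauchy--Schwarz and $fw'\lap1$, the contribution of $u'$ is $\lap J^{1/2}(\int z|u'|^2)^{1/2}\lap J$.

By \eqref{stress} and \eqref{hardy}, the first term is at most
\[
-\int\big[(f/r-f')\,u_r'^2+f'u_z'^2\big]+P^CJ .
\]
This gives \eqref{vir1}. On $[\frac18,2\bar R]$ both coefficients equal $\frac12r^{-1/2}$. Let $\beta(r)$ be $\frac12r^{-3/2}$ times a cutoff that is supported in this interval and equals $1$ on $[\frac15,\bar R]$. Then
\[
\int\beta r|u'|^2=\int\beta\psi'\mu'+\frac12\int(\beta'/r)'\psi'^2 .
\]
The first integral on the right is at least $R_1^{-3/2}E(\mu_1)$. The second is $\lap J$, by \eqref{hardy} and the identity $\int\psi'^2dz=-2\int z\psi'\pr_z\psi'\,dz$. This proves \eqref{vir2}.
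\end{proof}

\section{The collision of one layer}\label{sec:collision}

When $Z$ is below $Z_*$, we can no longer confine layer $m$. It must still be followed almost down to the height $\ep$, or it could leave with a fixed fraction of the energy.

\begin{lem}[Main Lemma II]\label{lem:main2}
Suppose that at the time $T_m\le\frac12$ we have $Z=Z_*$, $R\ge\frac35$, and $H_*:=H(X,\theta)\ge\frac12E_0$. Then there are a time $t_1\le T_m+\ep^{1/3}$, with $t_1<T_{m+1}$, and a radius $R_1\in[\frac12,2^{3m}]$, such that at time $t_1$
\[
J\le P^{41A}\ep,\qquad E(\om_{\ge m})\ge H_*-P^{-1},\qquad\int_{|r-R_1|\ge1/P}\om_{\ge m}\le P^{-1}.
\]
If $m<n$, then $Z_+\ge\ep$ on $[T_m,t_1]$, and
\begin{equation}\label{handover}
R_1\,\Th_{m+1}^*(T_m)\ge(1-CA4^{-m})H_* .
\end{equation}
\end{lem}

\begin{proof}
In this proof $\mu=\om_{\ge m}$, $w=\om_{<m}$ and $\Th^*=\Th_m^*(T_m)$. Let $\hat\chi(r)$ equal $1$ on $[\frac16,\bar R]$ and be supported in $[\frac18,2\bar R]$. Put $E=E(\hat\chi\mu)$. We redefine the center $X=(R,Z)$ by
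\begin{equation}\label{center2}
\int(x-X)\,\chi(16|x-X|/Z)\,\mu=0 .
\end{equation}
At time $T_m$ this moves $X$ by $\tO(\ep)$. Let $\mu_1$ be the restriction of $\mu$ to $B(X,Z/4)$, and define
\begin{gather*}
\sigma=\ga-\int\mu+\int\min(1,|x-X|/Z)\,\mu,\qquad Y=\frac J{\ga\sqrt R},\qquad\lambda=\log\frac YZ,\\
D=R\Big[\Th^*+\frac{\ga^2}{4\pi}\log\frac{2J}\ga\Big]-E .
\end{gather*}
Thus $\sigma$ measures the stray vorticity, $Y$ is the height predicted by the moment $J$, and $D$ is the energy deficit. By Lemma \ref{lem:main1}, \eqref{Hsmall} and \eqref{J0}, at time $T_m$ we have $\sigma+|\lambda|\lap\ep/Z_*$, $|D|\lap Z_*$ and $E=H_*+\tO(\ep)$.

We continue as long as $Y\ge P^{40A}\ep$, under the bootstrap assumptions
\begin{equation}\label{boot}
\sigma+|\lambda|\le\bar\sigma:=P^{7A}\ep/Y,\qquad Y\le2Z_*,\qquad E\ge\tfrac13E_0,\qquad\tfrac12\le R\le2^{3m}.
\end{equation}
Note that $Z\le\bar\sigma\le P^{-33A}$. Since $\sigma\ll\ga_+$, the inner core $\mu_+$ lies in $B(X,Z/8)$. So $t<T_{m+1}$ and $Z_+\ge\ep$. By \eqref{nash}, $\mu-\mu_+\lap r\ep^{-2}$ up to a negligible density.

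\emph{Step 1: the speed.} The derivative of \eqref{center2} in $X$ is $-\ga\,\mathrm{Id}+O(\sigma)$. In its time derivative, write
\[
r^{-1}\nab_x^\perp\GG=-\frac1{2\pi}\nab_x^\perp\log\frac{d}{|x-\bar y|}+\tO(1+\log_+(1/d)).
\]
The test function is linear on $B(X,Z/8)$, and its Hessian is $O(1/Z)$. So the symmetrized term from $\log d$ is $O(\ga\sigma/Z)$. The reflected term is $\frac{\ga^2}{4\pi Z}(1,0)+O(\ga\sigma/Z)$. All other terms are $\tO(1)$. Hence
\begin{equation}\label{speed}
\dot R=\frac\ga{4\pi Z}\big(1+O(\sigma/\ga)+\tO(Z)\big)>0 .
\end{equation}

\emph{Step 2: the energy.} Let $\hat\psi=\psi_{\hat\chi\mu}$. Then $\dot E=\int\mu\,(u\cdot\nab+\nu\LL)(\hat\chi\hat\psi)$. The viscous part is $\tO(1)$ by \eqref{rate}. The field $u_w$ is log-Lipschitz, so after symmetrization its part is $\lap\iint(1+\log_+\frac1d)\hat\chi\mu\,\hat\chi\mu+1\lap1$.

For the part of $u_\mu$, write $\hat\psi=\hat\chi\psi_\mu+\mathcal C$, where $\mathcal C=\int(\hat\chi(y)-\hat\chi(x))\GG\mu\,dy$. Since $u_\mu\cdot\nab\psi_\mu=0$, this part equals
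\[
\int\mu\,\psi_\mu u_\mu\cdot\nab\hat\chi^2+\int\mu\,u_\mu\cdot\nab(\hat\chi\mathcal C).
\]
Let $\chi_2(r)$ equal $1$ on $[\frac14,\frac12\bar R]$ and be supported in $[\frac15,\frac23\bar R]$. The function $\chi_2\mathcal C$ is odd in $z$, with $C^2$ norm $\lap\sigma$. By \eqref{stress} it contributes $\tO(\sigma)$. What remains is supported at distance at least $\frac14$ from $X$. There the mass is at most $\sigma$, and \eqref{kernel} and \eqref{bdd} give $|u_\mu|\lap\bar\sigma^{1/2}/\ep$ and $\psi_\mu+|\mathcal C|+|\nab\mathcal C|\lap\bar\sigma$. Since $\bar\sigma^{5/2}/\ep\le\ep/Y^2$, we obtain
\begin{equation}\label{Edot}
|\dot E|\lap1+\ep/Y^2 .
\end{equation}

\emph{Step 3: the deficit controls the errors.} By \eqref{kernel} and \eqref{bdd},
\begin{equation}\label{E1}
0\le E-E(\mu_1)\lesssim\ga\sigma+\ep^{10}.
\end{equation}
Let $\ell=\log(Z/a)\ge\log P$, $S_1=\iint\log_+(d/a)\,\mu_1\mu_1$ and $\ga_1=\int\mu_1$. On the support of $\mu_1$,
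\[
\log|x-\bar y|\le\log2Z+C(|x-X|+|y-X|)/Z .
\]
We combine this with \eqref{expand}, Lemma \ref{lem:static}, and $\Th_m^*(t)\le\Th^*$. The result is
\[
E(\mu_1)\le R\Big[\Th^*+\frac{\ga^2}{4\pi}\log(2Z\sqrt R)\Big]-\frac R{4\pi}\big[S_1+\ga(\ga-\ga_1)\ell\big]+CR\ga\sigma+\tO(Z).
\]
For $d\le Z$ we have $d/Z\le ea/Z+\log_+(d/a)/\ell$. By \eqref{center2}, $X$ is the center of mass of a part of $\mu_1$ of mass at least $\ga/2$. So Jensen's inequality gives
\[
\ga\sigma\le\ga(\ga-\ga_1)+2S_1/\ell+\tO(\ep/Z).
\]
Also $J\ge\int fz\mu_1$, which gives $\lambda\ge-C\sigma/\ga-CZ$. Since $\ell\gg2^{Cm}$, these bounds combine to
\begin{equation}\label{coerce2}
\frac{R\ga^2}{4\pi}\lambda_++\frac{R\ell\ga\sigma}{20\pi}\le D+\tO(Y+\ep/Y).
\end{equation}

\emph{Step 4: the growth of the deficit.} Put $\Lambda=E/(\ga R^2Y)$. By \eqref{vir2} and \eqref{E1},
\begin{equation}\label{Jdot}
-\dot J/J\ge\Lambda\big(1-2^{Cm}\ga\sigma-P^CY\big).
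\end{equation}
We have
\[
\dot D=\frac{\dot R}R(D+E)+\frac{R\ga^2}{4\pi}\frac{\dot J}J-\dot E .
\]
By \eqref{speed}, the main part of $\dot RE/R$ is $\Lambda\frac{R\ga^2}{4\pi}e^\lambda$. By \eqref{Jdot}, the main part of the second term is $-\Lambda\frac{R\ga^2}{4\pi}$. Using also \eqref{Edot} and $\Lambda Y\ge P^{-1}$, we get
\[
\dot D\le\Lambda\Big[\frac{R\ga^2}{4\pi}(1+\bar\sigma)\lambda_++2^{Cm}\ga\sigma+2^{Cm}\ga^2D_++P^C(Y+\ep/Y)\Big].
\]
The first two terms are bounded together by \eqref{coerce2}, with constant $1+\bar\sigma$. This constant is the essential point. In the variable $s=\log(J(T_m)/J)$, which is increasing and at most $L$, we obtain
\[
\frac{dD_+}{ds}\le\Big(1+\frac{2^{Cm}}L\Big)D_++P^C\Big(J+\frac\ep J\Big).
\]
Since $\exp(2^{Cm})\le P$, integration gives $JD_+\lap Z_*^2=P^{6A}\ep$. By \eqref{coerce2},
\[
|D|+\sigma+|\lambda|\lap P^{6A}\ep/Y .
\]
This improves the first bound in \eqref{boot}. The second holds because $J$ decreases and $R$ increases. By \eqref{Jdot} we have $-\dot J\gtrsim1$. So the elapsed time is $\lap Z_*$, and \eqref{Edot} shows that $E$ changes by $\tO(Z_*+P^{-40A})$. Finally, by Lemma \ref{lem:static} the bracket in the definition of $D$ is at least $c\ga^2\log P$. This improves the upper bound on $R$.

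We therefore reach a time $t_1$ at which $Y=P^{40A}\ep$, and we set $R_1=R(t_1)$. Only \eqref{handover} remains. At $t_1$ we have $\log(2J/\ga)\le-L+41A\log P$. By \eqref{recur}, $\Th^*\le\Th_{m+1}^*(T_m)+\frac{\ga^2}{4\pi}(L+1)$. So the bound on $D$ gives
\[
R_1\big[\Th_{m+1}^*(T_m)+CA2^{-3m}\big]\ge H_*-P^{-1}.
\]
Since $\Th_{m+1}^*\ge c2^{-m}$, this proves \eqref{handover}.
\end{proof}

After $t_1$ we give up all control of layer $m$. The inner core nevertheless escapes from it without moving back toward the axis.

\begin{lem}\label{lem:release}
In Lemma \ref{lem:main2}, let $m<n$. There is a time $\tau\le t_1+\ep^{1/2}$, with $\tau\le T_{m+1}$, at which $Z_+=\ep^{10}=P_+^{-10}$ and $R_+\ge R_1-3/P$.
\end{lem}

\begin{proof}
As long as $t\le T_{m+1}$ and $Z_+\ge\ep^{10}$, we have $E(\mu_+)\ge c\ga_+^2L_+\gtrsim1$. Then \eqref{vir2} gives $-\dot J\gtrsim1$. Since $J\ge0$, this lasts for a time at most $\ep^{1/2}$.

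Let $g(r)$ be non-increasing, equal to $1$ for $r\le R_1-2/P$ and to $0$ for $r\ge R_1-1/P$. Apply \eqref{weak} to $\int g\,\om_{\ge m}$. The reflected kernel contributes $-r^{-1}g'(r)\,\pr_zG(x,\bar y)\le0$. The kernel $G(x,y)$ contributes
\[
\tfrac12\big(g'(r)/r-g'(r')/r'\big)\pr_zG=\tO(1).
\]
The outer field and the viscosity also contribute $\tO(1)$. So $\int g\,\om_{\ge m}\le P^{-1}+P^C\ep^{1/2}<\frac12\ga_+$ throughout the interval. This forces $R_+\ge R_1-3/P>\frac13$. By Lemma \ref{lem:main1}, the interval can only end with $Z_+=\ep^{10}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The cascade}

We may assume that $\eta$ and $T$ are small. Write $H_m=H(X_m,\theta_m)$. We construct times $\tau_m\le T_m$ with $Z_m(\tau_m)\le P_m^{-10}$ and
\begin{equation}\label{induct}
H_m(\tau_m)\ge\Big(1-\frac\eta8-CA\sum_{j_0\le j<m}4^{-j}\Big)E_0 .
\end{equation}
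For $m=j_0$ take $\tau_m=t_*$, and use Lemma \ref{lem:initial} and Lemma \ref{lem:main1}(b).

Suppose that $\tau_m$ is given. By Lemma \ref{lem:main1}(d), $T_m\le\tau_m+P^{-9}$. On $[\tau_m,T_m]$ we have $|u_w(X)|\lesssim P$ and $|u_{w,z}(X)|\le P^3Z$. Since $\nab_X H\cdot U=0$, part (c) gives
\[
|\dot H_m|\le P^4+\tO(\ep/Z^2)+\nu\int r\mu^2 .
\]
If $m=j_0$, the integral of the last term tends to $0$ as $n\to\infty$, by \eqref{qbound} and \eqref{disq}. If $m>j_0$, then $t\ge T_{j_0}\ge P^{-1}$, and this term is at most $P^2$ by \eqref{rate}. In both cases $H_m$ changes by at most $P^{-1}$.

We have $\theta_m\le\Th_{j_0}^*(0)+\ep^{1/3}\le1.1E_0$. So \eqref{Hsmall} gives $R\ge\frac35$ on this interval. Therefore $Z_m(T_m)=Z_*$, and Lemma \ref{lem:main2} applies.

If $m<n$, let $\tau_{m+1}$ be the time from Lemma \ref{lem:release}. By parts (b) and (c) of Lemma \ref{lem:main1} at level $m+1$, and by \eqref{rate},
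\[
\theta_{m+1}(\tau_{m+1})\ge\Th_{m+1}^*(T_m)-\ep^{1/4}.
\]
At this time $\ga_+^2|\log Z_+|\le C4^{-m}\theta_{m+1}$. So \eqref{Hsmall}, \eqref{handover} and Lemma \ref{lem:release} give \eqref{induct} for $m+1$.

Each step takes time at most $2P_m^{-9}$. If $j_0$ is large, we therefore arrive, at level $n$, at a time $t_1\le T/2$ with
\begin{equation}\label{arrive}
J(t_1)\le P^{41A}\ep,\qquad E(\om_n(t_1))\ge(1-\eta/2)E_0 .
\end{equation}

\subsection{The dissipation}

We now work at level $n$, on the interval $\mathcal I=[t_1,t_1+\ep^{1/100}]$. By \eqref{vir1} and \eqref{arrive},
\begin{equation}\label{final}
\sup_{\mathcal I}J+\int_{\mathcal I}\int(1+r)^{-11/10}\,r|u'|^2\,dt\le P^{42A}\ep .
\end{equation}
Let $\rho=\ep^{-1/2}$, and split $\mu'=\mu_{\rm in}+\mu_{\rm out}$ at $r=\rho$. Integration by parts and Hardy's inequality give
\[
E(\mu_{\rm in})\le\tfrac12\int\chi(3r/\rho)^2\psi'\mu'\le C\int_{r\le2\rho}r|u'|^2 .
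\]
By \eqref{final}, the average of $E(\mu_{\rm in})$ over $\mathcal I$ is at most $\ep^{2/5}$.

For any $h>0$, \eqref{kernel} gives $\GG\le C\sqrt{rr'}\,(zz'/h^2+\log_+(h/d))$. Using Young's inequality and optimizing in $h$, we find
\[
E(\mu_{\rm out})\le C\Big(\int\sqrt r\,z\,\mu_{\rm out}\Big)\Big(\int r\om^2\Big)^{1/2}\lesssim\rho^{-2/5}J\Big(\int r\om^2\Big)^{1/2}.
\]
The energy equality gives $\nu\int_{\mathcal I}\int r\om^2\le E_0$, and $\nu=\ep^2/P$. So the average of $E(\mu_{\rm out})$ over $\mathcal I$ is at most $\ep^{1/10}$. Since $E^{1/2}$ is a norm, there is a time $t_2\in\mathcal I$ with $E(\mu'(t_2))\le C\ep^{1/10}$.

It remains to estimate $w'$. Since $\GG\ge0$, \eqref{arrive} gives
\[
E(w'(t_1))\le E(\om(t_1))-E(\om_n(t_1))\le\tfrac12\eta E_0 .
\]
Also $\frac d{dt}E(w')=\int\om_{<n}(u\cdot\nab+\nu\LL)(\chi_1\psi_{w'})$. We have $|\nab(\chi_1\psi_{w'})|\lap\chi_1r$ and $r\chi_1^2\om_{<n}\lap1$. So Cauchy--Schwarz and $\int r|u|^2\le2E_0$ give $\frac d{dt}E(w')\le P^C$. For large $n$ we conclude that
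\[
E(\om(t_2))^{1/2}\le E(w'(t_2))^{1/2}+E(\mu'(t_2))^{1/2}\le(\eta E_0)^{1/2}.
\]
Since $t_2\le T$, Theorem \ref{thm:main} follows from the energy equality. \qed

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
The truncated data $\sum_{j\le N}\om_{0,j}$ are smooth, and they converge to $\om_0$ in $L^1$ and in energy. For fixed $\nu_n$ the corresponding solutions converge, and the dissipation is lower semicontinuous. Take $N=N(n)\ge n$ large enough.
\end{proof}

\section{Concluding Remarks}

The singularity of the datum is needed in this symmetry class. Smooth, decaying axisymmetric data without swirl give global smooth Euler flows, and then there is no anomaly. Our vorticity is only slightly better than integrable. A formal computation with a core $|x-X_0|^{s-2}$ predicts the same finite time cascade for $0<s<\frac12$. This suggests that there are examples with vorticity in $L^p$ for every $p<\frac43$, but we have no proof.

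The viscosities $\nu_n$ are placed so that one layer sits just above the viscous scale. We expect the same datum to dissipate for all small $\nu$. A more serious question is whether the dissipation can be kept in a bounded region. Here the rings are stretched by an unbounded factor, and axial symmetry makes that possible only at infinity. It also remains open whether unforced viscous flows can dissipate while staying bounded in the Onsager-critical classes discussed in \cite{Is1}.

\end{document}
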